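\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Ycal}{\mathcal Y}
\newcommand{\Sf}{\mathfrak S}
\newcommand{\Mb}{\mathbf M}
\newcommand{\Fi}{\mathrm{Fi}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Sp}{Sp}
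\DeclareMathOperator{\PGL}{PGL}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Sporadic reflection covering groups]{The Monster, the Baby Monster and the Fischer groups as reflection covering groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Engel and Looijenga have proved Allcock's conjecture that the universal reflection cover of a certain $13$-dimensional ball quotient has the Bimonster as its covering group. We show that this cover remains universal on nine of its subball quotients. The Monster, the Baby Monster, $3.\Fi_{24}$, $\Fi_{23}$ and $\Fi_{22}$ are thereby the reflection covering groups of ball quotients of dimension $12$, $11$, $11$, $10$ and $9$. In particular, the mirrors of the Bimonster cover are simply connected. The case of $\Fi_{23}$ confirms an expectation of Looijenga.
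\end{abstract}

\maketitle

\section*{Introduction}

The complex $13$-ball is ramified with order three over an irreducible hypersurface of the Allcock ball quotient $\Xcal$. Allcock \cite{All09a} conjectured that the cover $\hat\Xcal\to\Xcal$ which is universal for ramification of order two has as its group the Bimonster $\Mb\wr\mu_2$, where $\Mb$ is the Monster. Allcock and Basak \cite{AB} showed that the group is the Bimonster or has order two. The main theorem of Looijenga's paper \cite{Loo} provides the Bimonster cover over a neighborhood of the cubic threefold locus, and Engel and Looijenga \cite{EL} proved the conjecture by extending that cover. In this paper we prove the corresponding statement for the Monster itself and for the other $Y$-groups.

We need some notation. Put $\Ecal=\ZZ[e^{2\pi i/3}]$ and $\theta=\sqrt{-3}$. An \emph{Eisenstein lattice} is a free $\Ecal$-module of finite rank with a $\theta\Ecal$-valued hermitian form, and a \emph{root} is a vector of norm $\la r,r\ra=3$. Let $\LL_1,\dots,\LL_4$ be the Eisenstein lattices with underlying root lattice $A_2,D_4,E_6,E_8$, and let $\HH$ be the hyperbolic plane. The Allcock lattice $\LL=3\LL_4\oplus\HH$ has signature $(13,1)$. Its unitary group $\Gamma$ acts on the ball $\BB=\BB(\LL)$ with quotient $\Xcal$. The roots perpendicular to a point $z\in\BB$ span an orthogonal sum of copies of the $\LL_i$ \cite[Thm.~3]{All09b}, the \emph{root lattice of $z$}. The image in $\Xcal$ of the points whose root lattice has a summand $\LL_3$ or $\LL_4$ is the \emph{cubic threefold locus} $K$.

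Let $\MM$ be the root lattice of some point. Let $\Xcal_\MM$ be the quotient of $\BB(\MM^\perp)$ by the group of elements of $\Gamma$ that preserve each irreducible summand of $\MM$, regarded as an effective orbifold. Its image in $\Xcal$ is called a \emph{root locus}. The mirrors that do not contain $\BB(\MM^\perp)$ define finitely many irreducible \emph{root divisors} in $\Xcal_\MM$. We call such a divisor \emph{ordinary} if its general point has root lattice $\MM\oplus\LL_1$. Take the orbifold fundamental group of the complement of the root divisors. Divide it by the squares of the meridians of the ordinary ones and by the meridians of the others. The result is the \emph{reflection covering group} $\Gcal(\MM)$.

Thus $\Gcal(0)$ is the Bimonster. It is also known that $\Gcal(\LL_4)=\Sf_{12}$ (Heckman \cite{Hec}) and that $\Gcal(\LL_3)$ is an orthogonal group in ten variables over $\FF_2$ \cite[Thm.~6.2]{Loo}. The introduction of \cite{Loo} suggests that other centralizers in the Bimonster should arise in this way, and specifically that $\Gcal(\LL_1\oplus\LL_2)$ should involve $\Fi_{23}$.

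\begin{maintheorem}
Let $\MM\subset\LL$ be a primitive sublattice which is an orthogonal sum of at most three copies of $\LL_1$ and $\LL_2$. Then $\Gcal(\MM)$ is the group in the last column of Table~\ref{tab:main}. Every connected component of the normalized pull-back of $\hat\Xcal\to\Xcal$ to $\Xcal_\MM$ has this group as its covering group and is simply connected as an orbifold.
\end{maintheorem}

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
$\MM$ & $\dim\Xcal_\MM$ & $pqr$ & $Y_{pqr}$ & $\Gcal(\MM)$\\
\hline\hline
$0$ & 13 & 444 & $\Mb\wr\mu_2$ & $\Mb\wr\mu_2$\\
$\LL_1$ & 12 & 443 & $2\times\Mb$ & $\Mb$\\
$2\LL_1$ & 11 & 433 & $2\times2.\mathrm B$ & $\mathrm B$\\
$\LL_2$ & 11 & 442 & $3.\Fi_{24}$ & $3.\Fi_{24}$\\
$3\LL_1$ & 10 & 333 & $2\times2^2.{}^2E_6(2)$ & ${}^2E_6(2)$\\
$\LL_1\oplus\LL_2$ & 10 & 432 & $2\times\Fi_{23}$ & $\Fi_{23}$\\
$2\LL_1\oplus\LL_2$ & 9 & 332 & $2\times2.\Fi_{22}$ & $\Fi_{22}$\\
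$2\LL_2$ & 9 & 422 & $O_8^+(3){:}2$ & $O_8^+(3){:}2$\\
$\LL_1\oplus2\LL_2$ & 8 & 322 & $2\times O_7(3)$ & $O_7(3)$\\
$3\LL_2$ & 7 & 222 & $3^5{:}W(E_6)$ & $3^5{:}W(E_6)$\\
\hline
\end{tabular}
\medskip
\caption{The groups in ATLAS notation; $\mathrm B$ is the Baby Monster.}\label{tab:main}
\end{table}

The first row is the theorem of Engel and Looijenga, and we use it to prove the other nine. Together with the case $\LL_3$, the table accounts for every root locus of dimension at least ten. Engel and Looijenga have also announced that a mirror of $\hat\Xcal$ has a smooth projective compactification with a faithful action of the Monster \cite[Thm.~1.7]{EL}. By the second row, that twelvefold is simply connected.

Some restriction on $\MM$ is necessary, since $\Gcal(3\LL_4)$ is infinite (see Subsection~\ref{ss:DM}). We do not determine $\Gcal(\MM)$ for all root loci. The largest one that remains open is that of $4\LL_1$, of dimension nine.

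The paper has two parts. Part~I proves the Main Theorem, assuming one result on cubic threefolds (Theorem~\ref{thm:cubic}), and Part~II proves that result. Section~\ref{sec:flats} introduces the orbifolds we work with. Section~\ref{sec:conn} shows that $K$ has connected preimage in every connected cover of the loci in question. The idea of descending to $K$ by means of automorphic forms is taken from \cite{EL}. Their Theorem~1.4, as stated, gives no connectivity on a locus of dimension below twelve, so we prove what we need directly. Section~\ref{sec:Y} constructs generators along a $Y$-shaped diagram, in the manner of Conway and Pritchard \cite{CP}. Section~\ref{sec:proof} shows that they generate the whole group and satisfy the spider relation.

\smallskip
\noindent\emph{Conventions.} Orbifolds may have nontrivial generic inertia. Covers and fundamental groups are taken in the orbifold sense. We write $C_G(W)$ for a centralizer and $Z(W)$ for a center. The \emph{blocks} of a Young subgroup of a symmetric group are its orbits of size at least two, and its fixed points are called \emph{free}.

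\bigskip
\begin{center}\textbf{PART I: THE $Y$-GROUPS AS FUNDAMENTAL GROUPS}\end{center}

\section{Root lattices and flats}\label{sec:flats}

\subsection{Root lattices}
By a root lattice we always mean the root lattice of a point of $\BB$. For an Eisenstein lattice $\MM$, let $\MM^\vee$ be the lattice of vectors whose products with $\MM$ lie in $\theta\Ecal$, and put $\disc\MM=\MM^\vee/\MM$. The lattices $\LL_1,\LL_2,\LL_3,\LL_4$ have $1,4,12,40$ mirrors and discriminant modules $\FF_3,\FF_4,\FF_3,0$ \cite[\S4.1]{Loo}. In the first three cases a nonzero class has minimal norm $1,\frac32,2$, attained by $3,8,27$ vectors.

Let $\overline\MM$ be the primitive hull of a root lattice $\MM$. Then $\overline\MM/\MM\subset\disc\MM$ is the sum of a ternary and a quaternary \emph{glue code}. Suppose a nonzero word of one of these codes is supported on $a$ summands $\LL_1$ and $c$ summands $\LL_3$, respectively on $b$ summands $\LL_2$. Since $\overline\MM$ has no roots outside $\MM$,
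\begin{equation}\label{eq:glue}
a+2c\in\{6,9,\dots\},\qquad\text{respectively}\qquad b\in\{4,6\}.
\end{equation}
We write $(4\LL_2)'$ and $(2\LL_1\oplus2\LL_3)'$ for the overlattices defined by a single word of full support. They are unique up to isometry. We shall use the following result.

\begin{theorem}[{Engel--Looijenga \cite[Thm.~2.8]{EL}}]\label{thm:orbits}
Two root lattices with isometric primitive hulls are $\Gamma$-equivalent.
\end{theorem}

\subsection{Flats}
Let $\check\Xcal$ be the orbifold obtained from $\Xcal$ by changing the order along the discriminant from three to two \cite[\S3(6)]{All09a}. Its fundamental group is $\Gcal(0)$. If $x\in\check\Xcal$ has root lattice $\bigoplus_j\LL_{n_j}$, then the local group at $x$ has a normal Coxeter subgroup $W_x=\prod_j\Sf_{n_j+1}$. The quotient of a chart $V$ at $x$ by $W_x$ is the local quotient of $\BB$ by the triflection group, and the two stratifications correspond.

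Let $W$ be a product of symmetric groups. We define $\Ycal(W)$ as the orbifold of pairs $(x,\iota)$, where $\iota$ is an isomorphism of $W$ onto a parabolic subgroup of $W_x$ that takes transpositions to reflections. A chart at $(x,\iota)$ is the fixed space $V^{\iota(W)}$, acted on by the centralizer of $\iota(W)$ in the local group. We usually suppress $\iota$. A connected component of $\Ycal(W)$ is called a \emph{flat}. Its underlying variety is that of $\Xcal_\MM$ for a root lattice $\MM$ of the type of $W$. We put
\[
\Pi(W):=\pi_1\Ycal(W).
\]
If $W$ is parabolic in $W'$, restriction defines a map $\Ycal(W')\to\Ycal(W)$ and a homomorphism $C_{W'}(W)\times\Pi(W')\to\Pi(W)$. The root divisors correspond to the $W'$ that arise from $W$ by merging two orbits, where we allow additional free points. For such a $W'$,
\begin{equation}\label{eq:inertia}
C_{W'}(W)/Z(W)\ \text{ has order two if $W'=W\times\Sf_2$, and is trivial otherwise.}
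\end{equation}

\begin{lemma}\label{lem:flats}
\textup{(i)} If $W$ has at most three factors, all of degree at most five, and $W\neq\Sf_4^3$, then $\Ycal(W)$ is connected.

\textup{(ii)} If a root lattice $\MM$ is primitive and has at most one summand $\LL_4$, then the local group of $\check\Xcal$ at a general point $x$ of its root locus is $W_x$.

\textup{(iii)} If $\MM$ is in Table~\ref{tab:main} and $W$ has the type of $\MM$, then $\Gcal(\MM)$ is the quotient of $\Pi(W)$ by the image of $Z(W)$.
\end{lemma}

\begin{proof}
(i) By \eqref{eq:glue} a root lattice of this type is primitive. By Theorem~\ref{thm:orbits} we may place its summands in distinct summands $\LL_4$ of $\LL$, in the standard way. Then $\Gamma$ realizes every permutation of isomorphic summands.

(ii) Up to a scalar, an element of $\Gamma$ that fixes a general point of $\BB(\MM^\perp)$ is the identity on $\MM^\perp$. It then acts trivially on $\disc\MM$, and so lies in the triflection group of $\MM$ \cite[\S4.1]{Loo}.

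(iii) By \eqref{eq:glue}, part (ii) applies to $\MM$ and to all its root divisors. So $\Ycal(W)$ has generic inertia $Z(W)$, and \eqref{eq:inertia} gives the orders of the associated effective orbifold along the root divisors.
\end{proof}

\subsection{The Deligne--Mostow flat}\label{ss:DM}
Let $\Omega$ be a set of twelve elements. Let $\Hcal$ be the manifold of $\PGL_2(\CC)$-orbits of maps $\Omega\to\PP^1$ whose fibers have at most five elements. By Deligne and Mostow \cite{DM,Mos} (see also \cite{Hec} and \cite[\S\S3,4]{Loo}), $\Ycal(\Sf_5)$ is the orbifold $[\Hcal/\Sf_\Omega]$. At a point of it, $W_x$ is the product of $\Sf_5$ and the Young subgroup defined by the fibers. So for a Young subgroup $W'\le\Sf_\Omega$ with blocks of size at most five,
\[
\Ycal(\Sf_5\times W')=[\Hcal^{W'}/C_{\Sf_\Omega}(W')].
\]
The manifold $\Hcal^{W'}$ is nonempty and connected. For $W'=\Sf_5^2$ it is $\CC^\times$, which explains why $\Gcal(3\LL_4)$ is infinite.

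\begin{lemma}\label{lem:DM}
If $W'$ has at least five orbits on $\Omega$, then $\Hcal^{W'}$ is simply connected, and so $\Pi(\Sf_5\times W')=C_{\Sf_\Omega}(W')$.
\end{lemma}

\begin{proof}
We consider configurations in $\PP^1$ indexed by the orbits. The forbidden ones have codimension at least two, except for the collisions of two orbits of total size at least six. Any two such pairs of orbits overlap, since there is a fifth orbit. So these pairs form a triangle or have an orbit in common. Put the triangle at $0,1,\infty$, or put the common orbit at $\infty$. This presents $\Hcal^{W'}$ as the quotient, by a connected group, of the complement of a subset of codimension at least two in some $\CC^a\times(\PP^1)^b$.
\end{proof}

\subsection{Enlarging a root lattice}

\begin{lemma}\label{lem:enlarge}
Let $\MM$ be a root lattice and put $\NN=\MM^\perp$.

\textup{(i)} Suppose that $\rk\NN\ge3$ and that the $2$-primary part of $\disc\overline\MM$ has dimension at most two over $\FF_4$. Let $x$ be a minimal vector of $\LL_3^\vee$ for one summand $\LL_3$, or a sum of minimal vectors of $\LL_1^\vee$ for two summands $\LL_1$. If $x$ is perpendicular to the glue code, then it is the projection of a root of $\LL$. The mirror of this root meets $\BB(\NN)$, in points where the summands involved lie in a single irreducible summand of rank $4$, respectively of rank at least $3$.

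\textup{(ii)} Suppose that $\overline\MM$ is $(4\LL_2)'\oplus\KK$ or $(2\LL_1\oplus2\LL_3)'\oplus\KK$, where $\KK$ is one of $0$, $\LL_1$, $2\LL_1$, $\LL_2$, $\LL_1\oplus\LL_2$. Then the root lattice of some point of $\BB(\NN)$ has a summand $\LL_4$.
\end{lemma}

\begin{proof}
(i) Choose $y_0\in\NN^\vee$ with $x+y_0\in\LL$. Since $x$ has norm $2$, we need a vector $y$ of norm $1$ in $y_0+\NN$. The underlying quadratic form is indefinite of rank at least six, so by strong approximation this is a local question \cite[Ch.~9, Thm.~1.5]{Cas}. We have $\la y_0,y_0\ra\equiv1\bmod3$, so at the prime $3$ a multiple of $y_0$ by an element of $1+3\ZZ_3$ will do. At any other prime $\ell$ the coset is $\NN\otimes\ZZ_\ell$. By our hypothesis this has a nonzero unimodular summand, which represents $1$ because $\ell$ is unramified in $\Ecal$. Finally, $\MM$ and $x+y$ span a positive definite lattice, which gives the last assertion.

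(ii) The partitions $(3,3,3,3)$ and $(2,2,4,4)$ of $\Omega$ give root lattices $4\LL_2\oplus\LL_4$ and $2\LL_1\oplus2\LL_3\oplus\LL_4$. They have corank two, whereas their discriminant modules need four generators. So they are imprimitive, and by \eqref{eq:glue} their hulls are $(4\LL_2)'\oplus\LL_4$ and $(2\LL_1\oplus2\LL_3)'\oplus\LL_4$. Since $\KK$ embeds primitively in $\LL_4$, the assertion follows from Theorem~\ref{thm:orbits}.
\end{proof}

\begin{corollary}\label{cor:2A3}
Let $W'$ be a product of at most three groups $\Sf_2$ and $\Sf_3$. Every component of $\Ycal(\Sf_4\times\Sf_4\times W')$ has a point $x$ for which $W_x$ has a factor $\Sf_5$.
\end{corollary}

\begin{proof}
By \eqref{eq:glue} there is no quaternary glue. This excludes $W'=\Sf_3^3$, where the corank would be two and the discriminant module would need three generators. In the remaining cases the corank is at least three. If the root lattice is primitive, apply Lemma~\ref{lem:enlarge}(i) to a summand $\LL_3$. Otherwise, by \eqref{eq:glue}, every nonzero glue word is supported on both summands $\LL_3$ and on two summands $\LL_1$. The code then has dimension one, and Lemma~\ref{lem:enlarge}(ii) applies.
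\end{proof}

\section{Connectivity of the cubic threefold locus}\label{sec:conn}

\begin{theorem}\label{thm:conn}
Let $\Ycal$ be a flat whose root lattice $\MM\cong k_1\LL_1\oplus k_2\LL_2$ is primitive. Then the preimage of $K$ in any connected cover $\tilde\Ycal$ of $\Ycal$ is nonempty and connected.
\end{theorem}

\subsection{A lemma of Lefschetz type}
Automorphic forms are allowed to have a character of finite order. A form for a subgroup of finite index will be replaced without mention by the product of its translates.

\begin{lemma}\label{lem:lefschetz}
Let $\Ycal$ be a flat of dimension at least three, and let $h\ne0$ be a meromorphic automorphic form of negative weight on it, with polar set $E$. Then the preimage of $E$ in any connected cover of $\Ycal$ is nonempty and connected.
\end{lemma}

\begin{proof}
The set $E$ is nonempty because the weight is negative. We may assume that the cover is universal. Let $\tilde Y\to Y$ be the underlying map of analytic spaces, and let $\tilde E$ be the preimage of $E$. Using an invariant metric, choose pairwise disjoint open neighborhoods of the connected components of $\tilde E$ that are permuted by the covering group. Their union is the preimage of a neighborhood $U$ of $E$.

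After passing to a power of $h$, the forms of the opposite weight and character embed the Baily--Borel compactification of $Y$ in a projective space. Let $f_0,\dots,f_N$ be a basis of these forms. The rational functions $f_ih$ are holomorphic on $Y\smallsetminus E$. They embed in $\CC^{N+1}$ a smooth dense Zariski open subset $Y^\circ$, over which we may assume $\tilde Y$ to be unramified.

Let $\Sigma$ be a general linear section of $Y$ of dimension two. As $\dim Y\ge3$, its closure misses the cusps, so $\Sigma$ is compact. For a general linear combination $f$ of the $f_i$ and a general $c\in\CC$, put
\[
C=\{fh=c\}\cap\Sigma\cap Y^\circ .
\]
A general hyperplane section of a smooth connected quasiprojective variety of dimension at least two is connected, and its inclusion is surjective on fundamental groups \cite[II.5.1]{GM}. So $C$ is connected and $\pi_1(C)\to\pi_1(Y^\circ)$ is onto. Hence the preimage $\tilde C\subset\tilde Y$ is connected.

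Take $|c|$ large. Then $C\subset U$, because $fh$ is bounded on the compact set $\Sigma\smallsetminus U$. Therefore $\tilde C$ lies in the neighborhood of a single component $\tilde E_0$ of $\tilde E$, and $\tilde E_0$ is invariant under the covering group. Also, $fh$ has a pole along each irreducible component of $E$, so $C$ passes arbitrarily close to a general point of its intersection with $\Sigma$. It follows that $\tilde E_0$ contains a lift of each irreducible component of $E$. So $\tilde E_0=\tilde E$.
\end{proof}

\subsection{Quasi-pullbacks}
Allcock \cite[Thm.~7.1]{All00} constructed an automorphic form of weight $4$ on $\BB$ which vanishes simply along the mirrors and nowhere else. Let $\MM\subset\LL$ be primitive and positive definite, and put $\NN=\MM^\perp$. Divide Allcock's form by the linear forms defining the mirrors of $\MM$ and restrict to $\BB(\NN)$. This gives the \emph{quasi-pullback} $\Psi$ (compare \cite{BKPS}). Its weight is $4$ plus the number of mirrors of $\MM$. Its order along a hyperball is the number of mirrors that cut out this hyperball.

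The lattice $\LL$ is obtained from $\MM\oplus\NN$ by gluing along an anti-isometry of discriminant modules. Any other such gluing gives a unimodular lattice of signature $(13,1)$. It is again isomorphic to $\LL$ \cite[Lemma~2.6]{Bas}, and so yields another quasi-pullback on $\BB(\NN)$.

Now let $\MM$ be as in Theorem~\ref{thm:conn}. Then $\disc\NN\cong\FF_3^{k_1}\oplus\FF_4^{k_2}$, so that $k_1$ and $k_2$ are at most $\rk\NN=14-k_1-2k_2$. Hence
\begin{equation}\label{eq:range}
k_1+k_2\le7,\qquad k_1+3k_2\le14,\qquad\dim\BB(\NN)\ge3.
\end{equation}
We say that $y\in\NN^\vee$ has \emph{weight} $(a,b)$ if its class has $a$ nonzero ternary and $b$ nonzero quaternary coordinates. Then $\la y,y\ra\equiv-a-\frac32b\bmod3$.

Let $y\in\NN^\vee$ be primitive of positive norm. The order $\mu(y)$ of $\Psi$ along $y^\perp$ counts the roots $x+\lambda y$ with $x\in\MM^\vee$ and $\lambda\in\Ecal\smallsetminus\{0\}$, up to units. Since $\la y,y\ra\ge\frac12$, we may take $\lambda\in\{1,\theta,2\}$. The classes of $\disc\MM$ that contain vectors of norm less than $3$ have weight $(0,0)$, $(1,0)$, $(0,1)$, $(2,0)$, $(1,1)$. They contain $1,3,8,9,24$ such vectors, of norm $0,1,\frac32,2,\frac52$. This gives the complete list of root divisors in Table~\ref{tab:div}. The root lattice of the divisor is primitive exactly when $\lambda=1$ occurs.

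\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|c|c|}
\hline
row & $\la y,y\ra$ & weight & $\mu(y)$ & change in the root lattice & primitive\\
\hline\hline
1 & $3$ & $(0,0)$ & $1$ & $0\to\LL_1$ & yes\\
2 & $2$ & $(1,0)$ & $3$ & $\LL_1\to\LL_2$ & yes\\
3 & $3/2$ & $(0,1)$ & $8$ & $\LL_2\to\LL_3$ & yes\\
4 & $1$ & $(2,0)$ & $9+1$ & $2\LL_1\to\LL_3$ & yes\\
5 & $1/2$ & $(1,1)$ & $24+8+3$ & $\LL_1\oplus\LL_2\to\LL_4$ & yes\\
\hline
6 & $1$ & $(5,0)$ & $1$ & $0\to\LL_1$ & no\\
7 & $1/2$ & $(4,1)$ & $8$ & $\LL_2\to\LL_3$ & no\\
8 & $1/2$ & $(1,3)$ & $3$ & $\LL_1\to\LL_2$ & no\\
\hline
\end{tabular}
\medskip
\caption{The root divisors for a primitive $k_1\LL_1\oplus k_2\LL_2$.}\label{tab:div}
\end{table}

In rows 6 and 7 the glue is spanned by one ternary word, and in row 8 by one quaternary word of weight four. The divisors of rows 3, 4, 5 and 7 lie over $K$. Let $E$ be the union of the divisors of rows 1--5, together with those of row 7 if $k_1\le4$.

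\begin{lemma}\label{lem:form}
There is a meromorphic automorphic form of negative weight on $\BB(\NN)$ with polar set $E$.
\end{lemma}

\begin{proof}
Let $G$ be the orthogonal group of $\FF_3^{k_1}$ if $k_1\ge5$, and the unitary group of $\FF_4^{k_2}$ otherwise. Twisting the gluing by $\gamma\in G$ gives a quasi-pullback $\Psi_\gamma$ of the same weight as $\Psi$. Its order along $y^\perp$ is read off from the table after applying $\gamma$ to the class of $y$. Let $\bar\mu(y)$ be the average of these orders. The form
\[
h=\Psi^{-n|G|-1}\prod_{\gamma\in G}\Psi_\gamma^{\,n}
\]
has negative weight, and its order along $y^\perp$ is $n|G|(\bar\mu(y)-\mu(y))-\mu(y)$. For large $n$ it has a pole there if and only if $\mu(y)>0$ and $\bar\mu(y)\le\mu(y)$. This holds in rows 1--5, where $\mu(y)$ is maximal for the given norm.

For the other rows we use Witt's theorem. If $k_1\ge5$, row 8 does not occur, by \eqref{eq:range}. The $G$-orbit of a class in row 6 consists of classes in rows 4 and 6, and both occur. The same holds for row 7, with rows 5 and 7. So $\bar\mu>\mu$ in rows 6 and 7.

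If $k_1\le4$, row 6 does not occur. The orbit of a class in row 8 consists of classes in rows 5 and 8, and both occur, so $\bar\mu>\mu$. On the orbit of a class in row 7 the orders are $8$ or $0$, so $\bar\mu\le\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conn}]
We use induction on the dimension, and begin with three observations.

(a) \emph{Every root divisor of $\Ycal$ has a point over $K$.} For rows 1 and 2 this is the induction hypothesis. In row 6 the glue code has dimension one, so some word of weight two is perpendicular to it. Here $k_2\le2$, and Lemma~\ref{lem:enlarge}(i) applies. In row 8 the hull is $(4\LL_2)'\oplus\KK$. By \eqref{eq:range}, either $\KK$ is as in Lemma~\ref{lem:enlarge}(ii), or $\KK=3\LL_1$ and Lemma~\ref{lem:enlarge}(i) applies.

(b) \emph{If $k_1\ge5$, every divisor of row 7 meets a divisor of row 4.} Indeed, Lemma~\ref{lem:enlarge}(i) applies to two of the summands $\LL_1$ in the support of its glue word.

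(c) \emph{Every point $x\in\Ycal$ over $K$ lies on a divisor of rows 1--5 or 7.} Let $W\le W_x$ be the group of the flat, and consider its intersection with a factor of $W_x$ of degree four or five. If two orbits of this Young subgroup have total size at least four, merging them gives a divisor over $K$. Otherwise the Young subgroup is $\Sf_j$ with $j\le2$, and we have $\Sf_j<\Sf_{j+1}<\Sf_{j+2}$ in this factor. The divisor defined by $\Sf_{j+1}$ has a new summand $\LL_j$, which would have to be in the support of any nonzero glue word. But a root which extends $\LL_j$ to $\LL_{j+1}$ and is perpendicular to the other summands has a product outside $\theta\Ecal$ with such a word. So this divisor is in row 1 or 2.

By Lemmas~\ref{lem:lefschetz} and~\ref{lem:form} and by \eqref{eq:range}, the preimage $\tilde E\subset\tilde\Ycal$ of $E$ is nonempty and connected. Let $\tilde K$ be the preimage of $K$. An irreducible component $D$ of $\tilde E$ either lies in $\tilde K$, or is the image of a connected cover of a flat to which the induction hypothesis applies. In both cases $D\cap\tilde K$ is nonempty and connected.

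Suppose that two components $D$ and $D'$ meet and that neither lies in $\tilde K$. Locally they are hyperplanes, so $D\cap D'$ contains a root divisor of $D$. By (a), applied to $D$, this divisor meets $\tilde K$. It follows that $\tilde E\cap\tilde K$ is connected. By (b) and (c), so is $\tilde K$.
\end{proof}

\section{The $Y$-diagram}\label{sec:Y}

\subsection{The cubic threefold flat}
Let $\Tcal$ be the $\FF_2$-space of even subsets of $\Omega$ modulo complementation, with the quadratic form $\frac12|A|\bmod2$. The reflections of $\Orth(\Tcal)$ are given by the subsets of size two, which are the transpositions of $\Sf_\Omega$, and by those of size six, the \emph{hexads}.

By \cite[Thm.~6.2 and Cor.~8.6]{Loo} we have $\Pi(\Sf_4)=\Orth(\Tcal)$. The map $\Ycal(\Sf_5)\to\Ycal(\Sf_4)$ induces the inclusion $\Sf_\Omega\subset\Orth(\Tcal)$, and a reflection of $W_x$ that centralizes $\Sf_4$ gives a reflection of $\Orth(\Tcal)$.

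For a Young subgroup $W'\le\Sf_\Omega$, let $R(W')$ be the subgroup of $\Orth(\Tcal)$ generated by the reflections that centralize $W'$. These reflections are given by the subsets that split no block of $W'$. The following theorem is proved in Part~II.

\begin{theorem}\label{thm:cubic}
Let $W'\ne\Sf_3^3$ be a product of at most three groups $\Sf_2$ and $\Sf_3$. Then $\Ycal(\Sf_4\times W')$ is connected, and $\Pi(\Sf_4\times W')$ maps isomorphically onto $R(W')$.
\end{theorem}

The generators of $R(W')$ are all visible in Deligne--Mostow flats. In the next lemma, base points are taken in the simply connected manifold $\Hcal^{W'}$.

\begin{lemma}\label{lem:hexad}
For a five element subset $T\subset\Omega$, the group $\Pi(\Sf_4\times\Sf_T)\cong\Sf_8$ embeds in $\Orth(\Tcal)$. For $W'$ as in Theorem~\ref{thm:cubic}, every reflection that centralizes $W'$ comes from $\Pi(\Sf_5\times W')$, or from $\Pi(\Sf_4\times\Sf_TW')$ for some such $T$ that splits no block. In particular, the image of $\Pi(\Sf_4\times W')$ contains $R(W')$.
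\end{lemma}

\begin{proof}
Lemma~\ref{lem:DM}, applied with $\Sf_T$ in the role of $\Sf_5$, identifies $\Pi(\Sf_4\times\Sf_T)$ with $\Sf_8$. Its image contains $\Sf_{\Omega\smallsetminus T}$, so it embeds. Its $28$ transpositions map to reflections that centralize $\Sf_T$, and there are exactly $21+7$ of these.

The transpositions that centralize $W'$ lie in $\Pi(\Sf_5\times W')$. A hexad that splits no block contains a free point, after passing to its complement if necessary. Remove this point to get $T$. Write $\Sf_TW'=\Sf_T\times W''$. Our reflection then lies in $C_{\Sf_8}(W'')$, which is the image of $\Pi(\Sf_4\times\Sf_T\times W'')$ by Subsection~\ref{ss:DM}.
\end{proof}

\subsection{The nodes}
The partition $(5,5,2)$ of $\Omega$ gives a point $o\in\check\Xcal$ with
\[
W_o=S^1\times S^2\times S^3\times\la a\ra,\qquad S^i\cong\Sf_5.
\]
We use $o$ as base point for the flats of all parabolic subgroups of $W_o$. Let $c_i,d_i,e_i,f_i$ be a chain of Coxeter generators of $S^i$, and put $U^i=\la d_i,e_i,f_i\ra\cong\Sf_4$.

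For $\{i,j,k\}=\{1,2,3\}$, Lemma~\ref{lem:DM} gives $\Pi(U^i\times S^j\times S^k)\cong\Sf_3$. This group contains $a$. We let $b_i$ be one of its other two transpositions, chosen as follows. We choose $b_1$, $b_2$ and a numbering of $\Omega$ so that in $\Pi(S^3)=\Sf_\Omega$
\begin{equation}\label{eq:chain}
(f_1,e_1,d_1,c_1,b_1,a,b_2,c_2,d_2,e_2,f_2)=\bigl((1\,2),(2\,3),\dots,(11\;12)\bigr).
\end{equation}
The image of $b_3$ in $\Pi(U^3)=\Orth(\Tcal)$ is a reflection that centralizes $S^1\times S^2$, and it differs from $a$ by Lemma~\ref{lem:hexad}. After conjugating by $a$ if necessary, it is the hexad $\{1,\dots,6\}$.

By Lemma~\ref{lem:hexad} again, $b_3$ now commutes with $b_1$ in $\Pi(U^3\times S^2)$ and with $b_2$ in $\Pi(U^3\times S^1)$. It follows that \eqref{eq:chain} and the description of $b_3$ as a hexad remain valid when the three indices are permuted.

Let $p,q,r\in\{2,3,4\}$. The diagram $Y_{pqr}$ has a central node $a$ and three arms, which consist of the first $p$, $q$, $r$ terms of the sequences $b_i,c_i,d_i,e_i$. According as arm $i$ has length $4$, $3$ or $2$, put $W_i=1$, $\la f_i\ra$ or $\la e_i,f_i\ra$. In the rest of Part~I,
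\[
W=W_1\times W_2\times W_3.
\]
Its type is that of the lattice in row $pqr$ of Table~\ref{tab:main}. Each node of $Y_{pqr}$ defines an element of $\Pi(W)$. Let $H\le\Pi(W)$ be the subgroup they generate.

\begin{lemma}\label{lem:nodes}
The group $\Pi(U^k\times W_i\times W_j)$ is generated by $a$, $b_k$ and the nodes of the arms $i$ and $j$. The group $H$ contains its image, as well as the images of $\Pi(S^k\times W_i\times W_j)$ and of $C_{S^k}(W_k)$. In $H$ the nodes satisfy the Coxeter relations, and the longest element of every subdiagram $E_8$ is trivial.
\end{lemma}

\begin{proof}
Take $k=3$. By Lemma~\ref{lem:DM} and Theorem~\ref{thm:cubic} we may compute in $C_{\Sf_\Omega}(W_1W_2)\le R(W_1W_2)$. The reflections of a subdiagram $E_8$ act on $\Tcal$ through the nonsingular subspace $E_8/2E_8$. So the longest element acts trivially.

Apply this to the $E_8$ formed by $e_1,d_1,c_1,b_1,a,b_2,c_2,b_3$ in $\Orth(\Tcal)$. Removing $e_1$ leaves a diagram $E_7$, whose longest element therefore acts as the reflection in the radical of its span. That radical is spanned by $\{3,4\}+\{5,6\}+\{1,\dots,6\}=\{1,2\}$. So if the first arm has length at least three,
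\begin{equation}\label{eq:f}
f_1=(ab_1b_2b_3c_1c_2d_1)^9 .
\end{equation}
The same holds with the indices permuted. It is now clear from \eqref{eq:chain} that the asserted generators give all of $C_{\Sf_\Omega}(W_1W_2)$, and that $H$ contains the image of $C_{S^3}(W_3)$.

If $W_1W_2$ has at most one block, all hexads that centralize it are conjugate to $b_3$ under $C_{\Sf_\Omega}(W_1W_2)$. Suppose it has two blocks $B_1,B_2$. Then this is true of the hexads that contain $B_1$ and miss $B_2$. As the blocks have size at most three, two such hexads can meet in three points. Conjugating one by the other gives a hexad of free points. Up to complements, all remaining hexads are of this kind. So we obtain all of $R(W_1W_2)$.

Finally, each Coxeter relation involves at most two arms, and so follows from \eqref{eq:chain}.
\end{proof}

\subsection{The $Y$-presentations}
We also write $Y_{pqr}$ for the quotient of the Coxeter group of this diagram by the \emph{spider relation}
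\[
(ab_1c_1ab_2c_2ab_3c_3)^{10}=1.
\]
For $pqr=422$ we divide in addition by the longest element of a subdiagram $E_8$, which removes a center of order two. The next theorem combines the work of several authors, among them Conway, Norton and Soicher \cite{CNS}, Conway and Pritchard \cite{CP}, Norton \cite{Nor} and Ivanov. See \cite{Iva} for a unified account.

\begin{theorem}\label{thm:Y}
The groups $Y_{pqr}$ are as listed in Table~\ref{tab:main}, and the natural maps $Y_{pqr}\to Y_{444}$ are injective.
\end{theorem}

\section{The fundamental groups of the flats}\label{sec:proof}

We write $\Pi$ for $\Pi(W)$ and $\tilde\Ycal$ for the universal cover of $\Ycal(W)$. Put $I=\{i:W_i\ne1\}$.

\subsection{A graph}
Consider the pairs $(x,S)$, where $x\in\tilde\Ycal$ and $S\le W_x$ is a parabolic subgroup $\Sf_4$ or $\Sf_5$ such that each $W_i$ lies in $S$ or centralizes $S$. A \emph{vertex} is a connected component of the orbifold of these pairs. Its \emph{degree} is the degree $n$ of $S$, and its \emph{type} is $J=\{i\in I:W_i\le S\}$. We call it \emph{basic} if $|J|=1$. Two vertices are \emph{neighbors} if they contain pairs $(x,S)$ and $(x,S')$ for which $S$ and $S'$ are nested or centralize each other. If $S<S'$, we say that the second vertex \emph{extends} the first.

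The group $\Pi$ acts on this graph. Put $W_J=\prod_{i\in J}W_i$ and $W'=\prod_{i\notin J}W_i$. The orbits of vertices of degree $n$ and type $J$ correspond to the components of $\Ycal(\Sf_n\times W')$. The stabilizer $\Pi_v$ of such a vertex is the image of $C_S(W_J)\times\Pi(\Sf_n\times W')$. In particular, let $u_i$ and $v_i$ be the vertices of $(o,U^i)$ and $(o,S^i)$. Then Lemma~\ref{lem:nodes} gives
\begin{equation}\label{eq:stab}
\Pi_{u_i}\le H,\qquad\Pi_{v_i}\le H.
\end{equation}

A vertex $v$ of degree five is covered by $\Hcal^{W'}$. So it comes with a set $\Omega_v$ of twelve points and with blocks $B_i\subset\Omega_v$ for $i\in I\smallsetminus J$. Call $T\subset\Omega_v$ \emph{admissible} if it has four or five elements and splits no block. The locus where the points of $T$ collide is connected, and so defines a neighbor $v(T)$ of $v$. Every neighbor of $v$ is of this form or is extended by $v$. Nested or disjoint admissible sets give neighbors.

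It follows that a pair of neighbors, one of which has degree five, is determined up to $\Pi$ by the degrees, the types, and whether the pair is nested. By Lemma~\ref{lem:flats}(i) the same is true for a pair of basic neighbors of degree four.

\begin{lemma}\label{lem:graph}
The graph is connected. Two neighbors of degree four have a common neighbor of degree five.
\end{lemma}

\begin{proof}
Every factor of $W_x$ of degree four or five defines a vertex. So the vertices give a locally finite covering of the preimage of $K$ by closed connected sets. The vertices through a point $x$ are connected in the graph by way of the factors of $W_x$. Now apply Theorem~\ref{thm:conn}. The second assertion follows from Corollary~\ref{cor:2A3}.
\end{proof}

\subsection{Generation}

\begin{proposition}\label{prop:gen}
We have $H=\Pi$.
\end{proposition}

\begin{proof}
We color the vertices of degree five by elements of $\Pi/H$, equivariantly for $\Pi$. We shall see that two of them have the same color if they are neighbors or have a common neighbor of degree four. By Lemma~\ref{lem:graph} the color is then constant. So $\Pi$ has a fixed point in $\Pi/H$, and $H=\Pi$.

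If $I=\emptyset$, give $gv_1$ the color $gH$. This is well defined by \eqref{eq:stab}. Since $\Pi_{v_3}$ exchanges $v_1$ and $v_2$, neighbors of degree five have the same color, and we go on to Step~3. In Steps 1 and 2 we assume $I\neq\emptyset$.

\smallskip
\emph{Step 1: basic vertices.} For $i\in I$, give $gu_i$ and $gv_i$ the color $gH$. This colors all basic vertices, and it is well defined by \eqref{eq:stab}. A pair of basic neighbors is a translate of a pair among the $u_i,v_i$. So basic neighbors have the same color.

\smallskip
\emph{Step 2: vertices of degree five.} Let $w$ be a nonbasic vertex of degree five and of type $J\ne I$. Its basic neighbors are the $w(T)$ for which $T$ contains exactly one block. Those with a given block are connected by chains of nested admissible sets. For two blocks $B_i$ and $B_j$ there are disjoint such sets, of sizes five and four, because a third block has at most three points. So all basic neighbors of $w$ have the same color, and we give it to $w$.

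Let $w,w'$ be nonbasic neighbors of degree five, neither of type $I$. The blocks that belong to neither type lie among the seven points of $\Omega_w$ outside the set defining $w'$. If there are one or two such blocks, these seven points contain an admissible set with exactly one block. Then $w$ and $w'$ have a common basic neighbor, and so the same color. The only other possibility is that both types are empty and that there are three blocks, of sizes $2,2,2$ or $2,2,3$. Then the seven points contain an admissible set of size five with two blocks. It gives a common neighbor, which by the previous case has the color of both $w$ and $w'$.

It remains to color a vertex $w$ of degree five and type $I$ when $|I|=2$. Its neighbors of degree five are the $w(T)$ for all five element subsets $T\subset\Omega_w$. Any two such subsets are joined by a chain in which consecutive members are disjoint. So these neighbors have the same color, and we give it to $w$.

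Now any two neighbors, each of which is basic or of degree five, have the same color.

\smallskip
\emph{Step 3: the neighbors of a vertex $u$ of degree four.} We first show that every neighbor $w$ of degree five has the color of a vertex that extends $u$. We may assume that $u=w(T)$. If there is a free point $\xi\notin T$, then $w(T\cup\{\xi\})$ will do. If not, $\Omega_w\smallsetminus T$ consists of blocks $B,B',B''$ of sizes $2,3,3$. We then replace $w$ by $w(B\cup B')$ and are in the first case.

The group $\Pi_u$ is transitive on the vertices that extend $u$. So it suffices to show that $\Pi_u$ fixes the color of one neighbor of degree five.

Suppose first that the group $W'$ associated with $u$ is not $\Sf_3^3$. Since $\Ycal(\Sf_4\times W')$ is connected, some vertex $v$ extends $u$. By Theorem~\ref{thm:cubic} and Lemma~\ref{lem:hexad}, $\Pi_u$ is generated by elements that fix $v$ or fix some $v(T)$ with $|T|=5$. All these vertices have the same color, so $\Pi_u$ fixes it.

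Suppose finally that $W'=W=\Sf_3^3$. Then $u$ covers a flat of dimension four with root lattice $\MM=\LL_3\oplus3\LL_2$, which is primitive by \eqref{eq:glue}. Let $\LL_1(2)$ be the lattice generated by a vector of norm $6$. It is the complement of $\LL_1\oplus\LL_2$ in $\LL_4$, and so has the discriminant form of $\LL_3\oplus\LL_2$ \cite[\S4.1]{Loo}. Hence
\[
\MM'=(4\LL_2)'\oplus\LL_1(2)
\]
has the same rank and discriminant form as $\MM$. It has $16$ mirrors, whereas $\MM$ has $24$. Gluing $\MM'$ and $\MM$ to $\MM^\perp$ gives quasi-pullbacks $\Psi'$ and $\Psi$. The quotient $\Psi'/\Psi$ has negative weight. It has no pole along an ordinary divisor, since $\Psi$ vanishes there simply and $\Psi'$ vanishes too.

By Lemma~\ref{lem:lefschetz} its polar set in $u$ is nonempty and connected. Along each irreducible component of that set a factor $\Sf_3$ or $\Sf_4$ grows. The component therefore lies on a neighbor of $u$ that is basic or of degree five. All vertices of these two kinds through a given point have the same color, by Step~2. So the polar set determines one color, and $\Pi_u$ fixes it. By the second assertion of Lemma~\ref{lem:graph}, it is the color of a neighbor of $u$ of degree five.
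\end{proof}

\subsection{The spider relation}
The group $\Pi(1)=\Gcal(0)$ is the Bimonster \cite[Thm.~1.1]{EL}, and we now know that the nodes generate it. If two adjacent nodes commuted there, the Coxeter relations would force all nodes to be equal. So adjacent nodes do not commute in $\Pi(1)$. In particular, the subgroups $\Sf_5$ and $W(E_6)$ defined by subdiagrams embed, as their proper quotients are abelian.

\begin{proposition}\label{prop:spider}
The spider relation holds in $\Pi(W)$.
\end{proposition}

\begin{proof}
It suffices to treat $W=\Sf_3^3$, since $\Pi(\Sf_3^3)$ maps to the other groups compatibly with the nodes. The Coxeter group of $Y_{222}$ is the affine Weyl group $\widetilde W=Q\rtimes W(E_6)$. Here $Q\subset P$ are the root and weight lattices of $E_6$, with roots of norm $2$. Let $\rho:\widetilde W\to\Pi$ be the natural map.

The spider word is $t^3$, where $t=ab_1c_1\sigma\in P\rtimes W(E_6)$ and $\sigma$ is the rotation $i\mapsto i+1$ of the diagram. On the simple affine roots, denoted like the nodes, $t$ acts by
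\begin{gather*}
a\mapsto b_1,\qquad b_1\mapsto a+b_2,\qquad b_2\mapsto a+b_3,\\
b_3\mapsto c_1\mapsto c_2\mapsto c_3\mapsto-(a+b_1+c_1).
\end{gather*}
The iterates of $a$ span the affine root lattice, and $t^{10}(a)-a$ is the null root. So $t^{10}$ is a translation, and the tenth power of the spider word lies in $3P$. We must show that $3P$ lies in $N:=Q\cap\ker\rho$.

The orbits of $\widetilde W$ on $P$ are the three cosets of $Q$. They are represented by the special vertices $p_1,p_2,p_3$ of the alcove, where $p_i$ is fixed by all nodes except $c_i$. By Lemma~\ref{lem:nodes}, $\rho$ maps the stabilizer of $p_i$ isomorphically onto $\Pi_{u_i}$. So $p_i\mapsto u_i$ extends to an equivariant map $\lambda\mapsto u(\lambda)$ from $P$ to the basic vertices of degree four.

Call two points of $P$ \emph{adjacent} if their difference is a minuscule weight. The $p_i$ are pairwise adjacent. Pairs of basic neighbors of degree four and of given types form one $\Pi$-orbit. So every basic neighbor of degree four of $u(\lambda)$ is $u(\lambda')$ for some $\lambda'$ adjacent to $\lambda$.

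This $\lambda'$ is unique. Otherwise, since $W(E_6)$ acts primitively on the $27$ candidates, $\Pi_{u_i}$ would fix $u_j$ for some $j\ne i$. Then $\Pi_{u_i}=\Pi_{u_j}$ would contain $c_i$. But the image of $\Pi_{u_i}$ in $\Pi(1)$ centralizes $d_i$, and $c_i$ does not.

Let $w$ be a vertex of degree five and of empty type. Then $\Omega_w$ consists of three blocks $B_i$ and three free points $\xi_i$. The vertices $u'_i=w(B_i\cup\{\xi_i\})$ are pairwise neighbors. We may assume that $u'_1=u_1$. Going around this triangle, we find successively adjacent points $\lambda_1=p_1,\lambda_2,\lambda_3,\lambda_4$ with images $u'_1,u'_2,u'_3,u'_1$. Put $\tau=\lambda_4-\lambda_1\in Q$. Then $\rho(\tau)$ lies in $\rho(Q)\cap\Pi_{u_1}$. This is an abelian normal subgroup of $W(E_6)$, and so it is trivial. Thus $\tau\in N$.

We claim that $\tau\ne0$. The group $\Sf_5$ of the vertex $w$ embeds in $\Pi$ and fixes each $u'_i$. If $\tau=0$, then by the uniqueness above this subgroup of $\Pi_{u_1}\cong W(E_6)$ fixes $\lambda_2$ and $\lambda_3$. But three pairwise adjacent points have stabilizer $W(D_4)$, whose order is prime to $5$.

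So $\tau$ is a nonzero sum of three minuscule weights of the same class. These weights have norm $\frac43$, and two distinct ones have product $\frac13$ or $-\frac23$. Hence $\tau$ has norm at most $12$. The $W(E_6)$-invariant sublattices of $Q$ are the multiples of $Q$ and of $3P$, so $N$ is $Q$, $2Q$ or $3P$. If $N=2Q$, then $\tau$ has norm $8$, which forces two of the three weights to be equal. The third would then lie in $2P$, which is absurd. So $3P\subset N$.
\end{proof}

We can now prove the Main Theorem, in a slightly sharper form.

\begin{theorem}\label{thm:main}
The nodes define an isomorphism $Y_{pqr}\cong\Pi(W)$, and the map $\Pi(W)\to\Pi(1)$ is injective.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:nodes} and Propositions~\ref{prop:gen} and~\ref{prop:spider}, the nodes define a surjection $Y_{pqr}\to\Pi(W)$. For $W=1$ both groups are the Bimonster, so this is an isomorphism. In general the composite
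\[
Y_{pqr}\to\Pi(W)\to\Pi(1)=Y_{444}
\]
is the natural map, which is injective by Theorem~\ref{thm:Y}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
A component of the pull-back of $\hat\Xcal$ to $\Ycal(W)$ is the cover defined by the kernel of $\Pi(W)\to\Pi(1)$. By Theorem~\ref{thm:main} it is the universal cover.

The group $S^1\times S^2\times S^3$ embeds in $\Pi(1)$, since its factors do and have trivial center. So $Z(W)$ embeds in $\Pi(W)=Y_{pqr}$, as a central subgroup of order $2^k$, where $k$ is the number of summands $\LL_1$. Table~\ref{tab:main} shows that this is the whole center. Lemma~\ref{lem:flats}(iii) now gives the last column of that table.
\end{proof}

\bigskip
\begin{center}\textbf{PART II: CUBIC THREEFOLDS WITH NODES AND CUSPS}\end{center}

\section{Proof of Theorem~\ref{thm:cubic}}\label{sec:cubic}

For $W'=1$ the theorem is the result of \cite{Loo} quoted above, because $\Orth(\Tcal)$ is generated by reflections. So assume $W'\ne1$, and let $\overline\Pi$ be the quotient of $\Pi(\Sf_4\times W')$ by $Z(W')$. By Lemma~\ref{lem:hexad} it suffices to show that $\Ycal(\Sf_4\times W')$ is connected and that
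\begin{equation}\label{eq:bound}
|\overline\Pi|\le|R(W')|/|Z(W')|.
\end{equation}

\subsection{Degenerations}
A cubic threefold is stable if its singularities are of type $A_1,\dots,A_4$. The complement of the image of $\Ycal(\Sf_5)$ in $\Ycal(\Sf_4)$ parametrizes the stable cubic threefolds \cite{ACT,LS}. At the point defined by such a threefold we have $W_x=\Sf_4\times W''$, where $W''$ is the product of the Weyl groups of its singularities. The quotient of a chart $V$ of $\Ycal(\Sf_4)$ by $W''$ is the base of its universal deformation \cite[Thm.~7.2, Prop.~7.4 and its proof]{Loo}.

So a dense open subset of $\Ycal(\Sf_4\times W')$ is the moduli space of cubic threefolds with numbered singular points of the types prescribed by $W'$. By Lemma~\ref{lem:flats}(ii) its generic inertia is $Z(W')$.

\begin{lemma}\label{lem:loop}
Consider a family of stable cubic threefolds over a disk. Suppose that the punctured disk maps to this moduli space and that the center maps to a general point of a root divisor. If the divisor is not ordinary, the boundary loop is trivial in $\overline\Pi$. If it is ordinary, the loop has order at most two, and it is trivial when the smoothing parameter of the new node vanishes to even order.
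\end{lemma}

\begin{proof}
Let $W''$ be the Weyl group of the central fiber. A small punctured disk lifts to $C_{W''}(W')\backslash V^{W'}$. So the loop is represented by an element of $C_{W''}(W')/Z(W')$, and \eqref{eq:inertia} applies. In the case of even order the disk lifts to $V^{W'}$.
\end{proof}

We use projection from a singular point \cite[\S3]{CML}, \cite[\S7.3]{Loo}. It relates the cubic threefold with affine equation $f_2+f_3=0$ to the canonical curve $f_2=f_3=0$ in $\PP^3$, of arithmetic genus four. The origin is an $A_1$-point when the quadric is smooth. When the quadric has rank three, it is an $A_2$, $A_3$ or $A_4$-point according as the curve misses the vertex, has a node there, or has a cusp there. The other singularities of the threefold are the suspensions of the other singularities of the curve, and this holds in families.

\subsection{Nodes only}
Let $W'=\Sf_2^k$ with $1\le k\le3$, and put $g=5-k$. (For $k=1$, compare \cite[\S8.2]{Loo}.) Let $\Ucal$ be the smooth connected stack of smooth curves of genus $g$ with $k-1$ numbered, pairwise disjoint, effective divisors of degree two. Pinching these divisors gives an integral curve of arithmetic genus four with nodes and cusps. A curve of bidegree $(3,3)$ on a smooth quadric with at most two nodes and no other singularities is irreducible. So our moduli space is open and dense in $\Ucal$, and in particular connected.

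The pinched curve is hyperelliptic along a locus of codimension $(g-2)+(k-1)=2$. Elsewhere its dualizing sheaf embeds it \cite{Ros}, as the intersection of a cubic with a quadric of rank at least three. It then defines a stable cubic threefold with at most $k$ singular points. The threefold determines the curve up to finitely many choices, so a divisor of $\Ucal$ outside our moduli space maps onto a dense subset of a root divisor. That root divisor is not ordinary. By Lemma~\ref{lem:loop}, $\overline\Pi$ is a quotient of $\pi_1(\Ucal)$.

The group $\pi_1(\Ucal)$ is the mapping class group of a surface of genus $g$ with $k-1$ marked pairs of points, divided by the half twists that exchange the two points of a pair. A Dehn twist about a nonseparating curve is the monodromy of a degeneration with one more node. So it has order at most two in $\overline\Pi$.

Forget the pairs one at a time. The kernel at each stage is a quotient of the fundamental group of the symmetric square of the surface punctured at the remaining pairs. That group is the first homology of the punctured surface, of rank $2g$, or $2g+1$ if one pair remains. It is generated by pushing a point along nonseparating simple loops. Such a push is a quotient of two commuting nonseparating twists, and so has order at most two.

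After the last stage we have the mapping class group of a closed surface modulo the squares of the nonseparating twists. This is $\Sp_{2g}(\FF_2)$, by Humphries \cite{Hum}. Therefore $|\overline\Pi|$ is at most
\[
|\Sp_8(\FF_2)|,\qquad2^6\,|\Sp_6(\FF_2)|,\qquad2^{4+5}\,|\Sp_4(\FF_2)|\qquad\text{for }k=1,2,3.
\]

Now let $\delta_1,\dots,\delta_k\in\Tcal$ be the blocks of $W'$. Each nonzero vector of the symplectic space $\delta_1^\perp/\delta_1$ has one lift on which the quadratic form is $1$. So $R(W')$ maps onto the subgroup of $\Sp_8(\FF_2)$ generated by the transvections that fix $\delta_2,\dots,\delta_k$. This is the full stabilizer of these vectors, of order
\[
2^{2g(k-1)+k(k-1)/2}\,|\Sp_{2g}(\FF_2)|.
\]
The kernel contains the reflection in $\delta_1$, and $|Z(W')|=2^k$. This gives \eqref{eq:bound}.

\subsection{At least one cusp}
Let $W'=\Sf_3\times W(\Phi)$, where the root system $\Phi$ is empty or of type $A_1$, $2A_1$, $A_2$ or $A_1+A_2$. Let $j\le1$ be the number of its components $A_2$. Project from the $A_2$-point given by the first factor, and take the double cover of the quadric cone branched along the curve and the vertex. This identifies our cubic threefolds with del Pezzo surfaces of degree one with numbered singular points of type $\Phi$. We refer to \cite[Ch.~8]{Dol} for the facts about these surfaces that we use.

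Up to $W(E_8)$ there is one embedding of $\Phi$, with numbered components, in $E_8$. So the minimal resolution of any of our surfaces is the blow-up of $\PP^2$ in eight points, with one curvilinear cluster of length $n+1$ for each component $A_n$ of $\Phi$. These configurations form an open subset of a smooth variety $B$. It is a product of copies of $\PP^2$, of the flag variety of $\PP^2$, and of an affine line bundle over that flag variety. Hence our moduli space is connected. Note that $B$ is simply connected.

Outside a subset of $B$ of codimension at least two, the clusters have distinct supports, the points are in almost general position, and the $(-2)$-curves span a root system of rank at most $\rk\Phi+1$. This system contains $\Phi$ as a parabolic subsystem, so its components are of type $A_n$ with $n\le4$. There the associated cubic threefold is stable. The blow-ups form a simultaneous resolution, so the smoothing parameter of a new node vanishes to even order. Let $B^\circ\subset B$ be the preimage of our moduli space. Its fundamental group is generated by meridians of the boundary divisors, and so by Lemma~\ref{lem:loop} the map $\pi_1(B^\circ)\to\overline\Pi$ is trivial.

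The index of the image of this map is at most the number of connected components of a general fiber of $B^\circ$ over the moduli space. Such a fiber is a union of $\PGL_3(\CC)$-orbits. Each is given by a marking of the surface that takes the $(-2)$-curves to the prescribed simple roots, component by component. The pointwise stabilizer of $\Phi$ in $W(E_8)$ is $W(\Phi^\perp)$, so there are at most $2^j|W(\Phi^\perp)|$ such markings. The Bertini involution acts freely on them and does not change the orbit. Hence
\[
|\overline\Pi|\le2^{j-1}|W(\Phi^\perp)|.
\]

On the other side, the fixed space of the first factor $\Sf_3$ in $\Tcal$ is a nonsingular quadratic space of dimension eight and Arf invariant zero. By Witt's theorem we may identify it with $E_8/2E_8$, compatibly with $\Phi$. So $R(W')$ contains the image of $Z(W')\times W(\Phi^\perp)\le W(E_8)$. The kernel of this map lies in $\{\pm1\}$. If $j=1$ the kernel is trivial, because the group fixes the component $A_2$ pointwise. Thus
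\[
|R(W')|\ge2^{j-1}|W(\Phi^\perp)|\cdot|Z(W')|.
\]
This proves \eqref{eq:bound} and completes the proof of Theorem~\ref{thm:cubic}.\qed

\begin{thebibliography}{99}

\bibitem{All00} D.~Allcock, \emph{The Leech lattice and complex hyperbolic reflections}, Invent. Math. \textbf{140} (2000), 283--301.

\bibitem{All09a} D.~Allcock, \emph{A monstrous proposal}, in: Groups and Symmetries, CRM Proc. Lecture Notes \textbf{47}, Amer. Math. Soc., 2009; arXiv:math/0606043.

\bibitem{All09b} D.~Allcock, \emph{On the $Y_{555}$ complex reflection group}, J. Algebra \textbf{322} (2009), 1454--1465.

\bibitem{AB} D.~Allcock, T.~Basak, \emph{The Deligne--Mostow $9$-ball, and the monster}, Geom. Topol. \textbf{29} (2025), 791--828.

\bibitem{ACT} D.~Allcock, J.~Carlson, D.~Toledo, \emph{The moduli space of cubic threefolds as a ball quotient}, Mem. Amer. Math. Soc. \textbf{209} (2011), no.~985.

\bibitem{Bas} T.~Basak, \emph{The complex Lorentzian Leech lattice and the Bimonster}, J. Algebra \textbf{309} (2007), 32--56.

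\bibitem{BKPS} R.~Borcherds, L.~Katzarkov, T.~Pantev, N.~Shepherd-Barron, \emph{Families of K3 surfaces}, J. Algebraic Geom. \textbf{7} (1998), 183--193.

\bibitem{CML} S.~Casalaina-Martin, R.~Laza, \emph{The moduli space of cubic threefolds via degenerations of the intermediate Jacobian}, J. Reine Angew. Math. \textbf{633} (2009), 29--65.

\bibitem{Cas} J.~W.~S.~Cassels, \emph{Rational Quadratic Forms}, Academic Press, 1978.

\bibitem{CNS} J.~H.~Conway, S.~P.~Norton, L.~H.~Soicher, \emph{The Bimonster, the group $Y_{555}$, and the projective plane of order $3$}, in: Computers in Algebra, Dekker, 1988, 27--50.

\bibitem{CP} J.~H.~Conway, A.~D.~Pritchard, \emph{Hyperbolic reflections for the Bimonster and $3\Fi_{24}$}, in: Groups, Combinatorics and Geometry, London Math. Soc. Lecture Note Ser. \textbf{165}, 1992, 24--45.

\bibitem{DM} P.~Deligne, G.~D.~Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986), 5--89.

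\bibitem{Dol} I.~Dolgachev, \emph{Classical Algebraic Geometry}, Cambridge Univ. Press, 2012.

\bibitem{EL} P.~Engel, E.~Looijenga, \emph{Allcock's monstrous proposal}, arXiv:2612.48418.

\bibitem{GM} M.~Goresky, R.~MacPherson, \emph{Stratified Morse Theory}, Springer, 1988.

\bibitem{Hec} G.~Heckman, \emph{The Allcock ball quotient}, arXiv:1307.1339.

\bibitem{Hum} S.~P.~Humphries, \emph{Normal closures of powers of Dehn twists in mapping class groups}, Glasgow Math. J. \textbf{34} (1992), 313--317.

\bibitem{Iva} A.~A.~Ivanov, \emph{$Y$-groups via transitive extension}, J. Algebra \textbf{218} (1999), 412--435.

\bibitem{Loo} E.~Looijenga, \emph{Cubic threefolds moduli and the Monster group}, arXiv:2310.20124.

\bibitem{LS} E.~Looijenga, R.~Swierstra, \emph{The period map for cubic threefolds}, Compos. Math. \textbf{143} (2007), 1037--1049.

\bibitem{Mos} G.~D.~Mostow, \emph{Generalized Picard lattices arising from half-integral conditions}, Publ. Math. IH\'ES \textbf{63} (1986), 91--106.

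\bibitem{Nor} S.~P.~Norton, \emph{Constructing the Monster}, in: Groups, Combinatorics and Geometry, London Math. Soc. Lecture Note Ser. \textbf{165}, 1992, 63--76.

\bibitem{Ros} M.~Rosenlicht, \emph{Equivalence relations on algebraic curves}, Ann. of Math. \textbf{56} (1952), 169--191.

\end{thebibliography}

\end{document}
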